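# The number of closed operator ideals on the classical Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that the algebra of operators on $\ell_\infty$ has exactly $2^{2^{\mathfrak c}}$ closed ideals. We also prove that there are exactly $2^{\mathfrak c}$ closed ideals of operators on $\ell_1\oplus c_0$ and on every infinite-dimensional separable $C(K)$ space not isomorphic to $c_0$. On $L_1$, every gap in the classical chain of ideals is either empty or contains $2^{\mathfrak c}$ closed ideals. This completes the count for all finite direct sums of classical spaces: the number of non-trivial closed ideals is $1$, $2^{\mathfrak c}$ or $2^{2^{\mathfrak c}}$.

## 1. Introduction

Write $\mathcal L(X)$ for the algebra of bounded operators on $X$, and put $\mathfrak c=2^{\aleph_0}$. Ideals are two-sided. Call $X$ *classical* if it is isomorphic to a finite direct sum of spaces from the list
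$$\ell_p,\quad L_p=L_p[0,1]\quad(1\le p\le\infty),\qquad C(K)\quad(K\text{ infinite, compact, metrizable}).$$
This includes $c_0$. The problem of counting the closed ideals of $\mathcal L(X)$ for such spaces goes back to Pietsch [P].

### Previous results

For $c_0$ and $\ell_p$ with $p<\infty$, the compact operators form the only non-trivial closed ideal [GMF]. Johnson and Schechtman [JS] proved that $\mathcal L(L_p)$ has $2^{\mathfrak c}$ closed ideals for $1<p\ne2<\infty$. Freeman, Schlumprecht and Zsák [FSZ] proved the same for $\ell_p\oplus\ell_q$ with $1\le p<q<\infty$, and for $\ell_p\oplus c_0$ with $1<p<\infty$.

The remaining cases are the spaces with no reflexive summand.

* For $\ell_\infty$, $C[0,1]$ and $L_1$, Johnson, Pisier and Schechtman [JPS] constructed $\mathfrak c$ closed ideals.
* For $\ell_1\oplus c_0$, Sirotkin and Wallis [SW] constructed $\aleph_1$ closed ideals. The exact number is asked for in [FSZ, §5].
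* For $C[0,\alpha]$ with $\omega^\omega\le\alpha<\omega_1$, the number is also asked for in [FSZ, §5]. These spaces are proposed there as candidates for having a countably infinite number of closed ideals.
* For $L_1$, Nasseri [N] recently found a fourth proper *large* closed ideal, meaning one not contained in the strictly singular operators. He also reports that Acuaviva has announced $2^{\mathfrak c}$ closed ideals in $\mathcal L(L_1)$, with details deferred.

### New results

**Theorem 1.**

(a) *$\mathcal L(\ell_\infty)$ has exactly $2^{2^{\mathfrak c}}$ closed ideals.*

(b) *If $K$ is an infinite compact metric space and $C(K)\not\cong c_0$, then $\mathcal L(C(K))$ has exactly $2^{\mathfrak c}$ closed ideals.*

(c) *$\mathcal L(\ell_1\oplus c_0)$ has exactly $2^{\mathfrak c}$ closed ideals.*

Part (a) uses no axioms beyond ZFC. It extends at once to every Banach space of cardinality $\mathfrak c$ containing $\ell_\infty$, such as $H^\infty$, $\ell_\infty/c_0$ and $\mathcal L(\ell_2)$. It also corrects a remark in [FSZ, §4] that $\mathcal L(\ell_p\oplus\ell_\infty)$ has exactly $2^{\mathfrak c}$ closed ideals. Only the lower bound is proved there.

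The classical closed ideals of $\mathcal L(L_1)$ form a chain
$$0\subset\mathcal K\subset\mathcal W\subset\mathcal R\subset\mathcal{DP}\subset\mathcal M\subset\mathcal L(L_1).$$
These are the compact, weakly compact, representable and Dunford–Pettis operators, and the unique maximal ideal. No closed ideal lies strictly between $0$ and $\mathcal K$, between $\mathcal W$ and $\mathcal R$, or between $\mathcal M$ and $\mathcal L(L_1)$; see [JPS, §1].

**Theorem 2.** *Each of the intervals $[\mathcal K,\mathcal W]$, $[\mathcal R,\mathcal{DP}]$ and $[\mathcal{DP},\mathcal M]$ contains $2^{\mathfrak c}$ pairwise incomparable closed ideals of $\mathcal L(L_1)$.*

In view of Acuaviva's announcement, we claim no priority for the total count for $L_1$. Our proof is independent of that work. Theorem 2 also locates the ideals, and the construction for $[\mathcal K,\mathcal W]$ is needed for Theorem 1(a).

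Together with [GMF], [JS] and [FSZ], these theorems give the complete answer.

**Theorem 3.** *Let $X$ be classical. The number of closed ideals of $\mathcal L(X)$ other than $0$ and $\mathcal L(X)$ is*

* *$1$, if $X$ is isomorphic to $c_0$ or to some $\ell_p$ with $p<\infty$;*
* *$2^{\mathfrak c}$, for every other separable $X$;*
* *$2^{2^{\mathfrak c}}$, if $X$ is non-separable.*

## 2. Preliminaries

We use real scalars. The complex case follows, because a closed ideal $\mathcal J$ gives the closed ideal $\mathcal J+i\mathcal J$ of operators on the complexification.

All the upper bounds $2^{\mathfrak c}$ and $2^{2^{\mathfrak c}}$ come from counting. We have $|\mathcal L(X)|\le\mathfrak c$ if $X$ is separable, and $|\mathcal L(X)|\le2^{\mathfrak c}$ if $|X|=\mathfrak c$. For the lower bounds we use Pospíšil's theorem that a set of infinite cardinality $\tau$ carries $2^{2^\tau}$ free ultrafilters.

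An *ideal* of $\mathcal L(V,W)$ is a subspace stable under composition with operators on $V$ and on $W$.

**Lemma 2.1.** *If $V$ and $W$ are isomorphic to complemented subspaces of $X$, then the ordered set of closed ideals of $\mathcal L(V,W)$ embeds in that of $\mathcal L(X)$.*

*Proof.* Choose $i_V:V\to X$ and $q_V:X\to V$ with $q_Vi_V=I$, and likewise for $W$. Given a closed ideal $\mathcal J$ of $\mathcal L(V,W)$, put
$$\widetilde{\mathcal J}=\{S\in\mathcal L(X):ASB\in\mathcal J\text{ for all }A\in\mathcal L(X,W),\ B\in\mathcal L(V,X)\}.$$
This is a closed ideal, and $i_WTq_V\in\widetilde{\mathcal J}$ if and only if $T\in\mathcal J$. ∎

The next criterion is a variant of the method of [JS] and [FSZ] that needs no unconditional structure. A *separating system* in $\mathcal L(V,W)$ consists of operators $(T_M)_{M\subset\mathbb N}$ and a bounded sequence $(\Psi_n)$ in $\mathcal L(V,W)^*$ such that:

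* **(S1)** $\Psi_n(T_M)\ge1/2$ whenever $n\in M$.
* **(S2)** For every $M$ and all contractions $A\in\mathcal L(W)$ and $B\in\mathcal L(V)$, we have $\Psi_n(AT_MB)\to0$ as $n\to\infty$ with $n\notin M$.

**Lemma 2.2.** *Given a separating system, let $\mathcal I_0\subset\mathcal I_1$ be closed ideals such that $\Psi_n\to0$ pointwise on $\mathcal I_0$ and every $T_M$ lies in $\mathcal I_1$. Then $[\mathcal I_0,\mathcal I_1]$ contains $2^{\mathfrak c}$ pairwise incomparable closed ideals.*

*Proof.* For a free ultrafilter $\mathcal U$ on $\mathbb N$, put
$$\mathcal J_{\mathcal U}=\{S\in\mathcal I_1:\lim_{n\to\mathcal U}\Psi_n(ASB)=0\text{ for all }A,B\}.$$
This is a closed ideal containing $\mathcal I_0$. It contains $T_M$ if and only if $M\notin\mathcal U$. ∎

Finally, every operator $A$ on $L_1$ of a probability space has a modulus $|A|$ of the same norm. Put $\rho(A)=\int|A|1\le\|A\|$. For a contraction $A$ and $L\ge1$, define
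$$A_L=1_{\{|A|1\le L\}}A.$$
Then $A_L$ is a contraction on $L_1$ and $|A_L|1\le L$. By interpolation and dominated convergence,
$$\|A_L\|_{p\to p}\le L\quad(1\le p\le\infty),\qquad \lim_{L\to\infty}\rho(A-A_L)=0.\tag{2.1}$$

## 3. Spaces of continuous functions

We prove Theorem 1(b). By the classification theorems of Bessaga–Pełczyński and Miljutin (see [R]), each space in that statement contains a complemented copy of $C[0,\omega^\omega]$. So it suffices to treat this one space.

Let $K_r=\{s\subset\mathbb N:|s|\le r\}$, a countable compact subset of $\{0,1\}^{\mathbb N}$. Put $h_n=n!$ and
$$X=\Big(\bigoplus_n\ell_\infty^{h_n}\big(C(K_{h_n})\big)\Big)_{c_0},\qquad Y=\Big(\bigoplus_nC(K_{h_n^2})\Big)_{c_0}.$$
The $r$th derived set of $K_r$ is a single point. Hence $X$ and $Y$ are hyperplanes in spaces $C(K)$ with $K$ countable and $K^{(\omega)}$ a single point. Both are therefore isomorphic to $C[0,\omega^\omega]$. We write elements of $X$ as $x=(x_{n,j})$, where $1\le j\le h_n$.

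Cut each $s\in K_{h_n^2}$ into consecutive pieces of size at most $h_n$:
$$s^{(j)}=\{k\in s:(j-1)h_n<|s\cap[1,k]|\le jh_n\},\qquad 1\le j\le h_n.$$
The map $s\mapsto s^{(j)}$ is continuous, since whether $k\in s^{(j)}$ depends only on $s\cap[1,k]$. Define contractions $T_M:X\to Y$ by
$$(T_Mx)_n(s)=\frac1{h_n}\sum_{j=1}^{h_n}x_{n,j}(s^{(j)})\quad(n\in M),\qquad (T_Mx)_n=0\quad(n\notin M).$$

Fix a free ultrafilter $\mathcal V$ on $\mathbb N$. Write $\operatorname{Lim}$ for the iterated limit $\lim_{k_1\to\mathcal V}\cdots\lim_{k_r\to\mathcal V}$. It depends only on tuples with $k_1<\dots<k_r$.

**Lemma 3.1.** *For $1\le i\le r$, let $(z^i_k)_k$ be a weakly null sequence in the unit ball of $X$. Then, for non-empty $M$,*
$$\operatorname{Lim}\Big\|T_M\sum_{i=1}^rz^i_{k_i}\Big\|\le1+\sup_{m\in M}\min\Big(h_m,\,1+\frac r{h_m}\Big).$$

*Proof.* Let $(Q_ax)_{m,j}(s)=x_{m,j}(s\cap[1,a])$ if $m\le a$, and $0$ otherwise. The $Q_a$ have finite rank and converge strongly to the identity, and $Q_0=0$.

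Fix $\varepsilon>0$. Put $a_0=0$ and write $z_i=z^i_{k_i}$. Once $a_{i-1}$ is given, all large $k_i$ satisfy $\|Q_{a_{i-1}}z_i\|<\varepsilon$. Given such a $k_i$, choose $a_i>a_{i-1}$ with $\|z_i-Q_{a_i}z_i\|<\varepsilon$. It suffices to estimate the norm for tuples obtained in this way.

Let $I_i=(a_{i-1},a_i]$, and fix $m\in M$ and $s\in K_{h_m^2}$. If $m\notin I_i$ and $s^{(j)}\cap I_i=\emptyset$, then
$$\big((Q_{a_i}-Q_{a_{i-1}})z_i\big)_{m,j}(s^{(j)})=0,$$
so $|(z_i)_{m,j}(s^{(j)})|\le2\varepsilon$. At most one $I_i$ contains $m$. Hence
$$\Big|\Big(T_M\sum_iz_i\Big)_m(s)\Big|\le1+\frac p{h_m}+2r\varepsilon,$$
where $p$ is the number of pairs $(i,j)$ with $s^{(j)}\cap I_i\ne\emptyset$.

Clearly $p\le|s|\le h_m^2$. Both $(I_i)$ and $(s^{(j)})$ are sequences of successive sets, so these pairs form a chain in the coordinatewise order. Thus also $p\le h_m+r$. ∎

Let $u^{n,j}_k\in X$ have only one non-zero coordinate, at $(n,j)$, equal to the function $s\mapsto1_s(k)$. As $k\to\infty$, these functions tend to zero pointwise and boundedly, hence weakly.

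Fix $n$, and put $h=h_n$ and $r=h^2$. For $s=\{k_1<\dots<k_r\}$ and $1\le l\le h$, let
$$y_l(s)=\sum_{j=1}^hu^{n,j}_{k_{(j-1)h+l}}.$$
The summands occupy different coordinates, so $\|y_l(s)\|=1$. Therefore
$$\Psi_n(S)=\operatorname{Lim}\frac1h\sum_{l=1}^h\big(Sy_l(s)\big)_n(s)$$
defines a functional of norm at most one. Since $k_{(j-1)h+l}\in s^{(j)}$, we have $\Psi_n(T_M)=1$ for $n\in M$.

Now let $n\notin M$, and let $A,B$ be contractions. Apply Lemma 3.1 to $z^i_k=Bu_k^{n,\lceil i/h\rceil}$. Use the first term of the minimum for $m<n$ and the second for $m>n$. This gives
$$|\Psi_n(AT_MB)|\le\frac1{h_n}\max\Big(1+h_{n-1},\ 2+\frac{h_n^2}{h_{n+1}}\Big)\le\frac2{n!}+\frac1n.$$
So we have a separating system, and Lemmas 2.1 and 2.2 prove Theorem 1(b). ∎

## 4. The space $\ell_1\oplus c_0$

We identify a graph with its adjacency matrix, and write $J$ for the all-ones matrix. We use the non-bipartite Ramanujan graphs of [LPS]:

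> For infinitely many $d$ there are finite $d$-regular graphs $H$ of arbitrarily large girth such that $\|H-\frac dvJ\|_{2\to2}\le2\sqrt d$, where $v$ is the number of vertices.

Choose such graphs $H_n$ on disjoint vertex sets $V_n$, with degrees $d_n$ and increasing sizes $v_n\ge2d_n$. We require, for $n\ge2$,
$$d_n\ge n^2d_{n-1},\qquad \operatorname{girth}(H_n)>4nv_{n-1}.$$
Let $V=\bigcup_nV_n$, and let $T_M:\ell_1(V)\to c_0(V)$ have matrix $\bigoplus_{n\in M}H_n$. For a matrix $S$, put
$$\Psi_n(S)=\frac1{v_nd_n}\sum_{x,y\in V_n}\Big(H_n(x,y)-\frac{d_n}{v_n}\Big)S(x,y).$$
Then $\Psi_n(T_M)=1-d_n/v_n\ge1/2$ for $n\in M$, and
$$|\Psi_n(S)|\le2\max_{x,y\in V_n}|S(x,y)|.\tag{4.1}$$
If $S(x,y)=\langle u_x,w_y\rangle$ for vectors in a Hilbert space, the spectral bound gives
$$|\Psi_n(S)|\le2d_n^{-1/2}\max_x\|u_x\|\max_y\|w_y\|.\tag{4.2}$$
This is the discrepancy estimate familiar from communication complexity [LS].

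To verify (S2), let $n\notin M$ with $n\ge2$, and let $A,B$ be contractions. For $x,y\in V_n$, put $a_x=A^*e_x$ and $b_y=Be_y$. These vectors lie in the unit ball of $\ell_1(V)$, and
$$(AT_MB)(x,y)=\langle a_x,T_Mb_y\rangle.$$
Let $F$ be the set of vertices at which one of these $2v_n$ vectors exceeds $1/n$ in absolute value. Then $|F|\le2nv_n$.

Split $T_M=H^0+H'+H''$ as follows. The matrix $H^0$ consists of the blocks with index less than $n$. Among the edges of the other blocks, $H'$ contains those that meet $F$, and $H''$ contains the rest.

*The part $H^0$.* We have $\|a_x\|_2\le1$ and $\|H^0b_y\|_2\le\sqrt{d_{n-1}}$. By (4.2), this part contributes at most $2/n$.

*The part $H'$.* A cycle in $H'$ would have length at most $2|F|\le4nv_n$, which the girth condition forbids. So $H'$ is a forest. Root its components, and let $R$ send each $e_z$ to the unit vector of the parent of $z$, or to $0$ if there is none. Then $H'=R+R^t$ and $\|R\|_{1\to2}\le1$. Since
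$$\langle a_x,H'b_y\rangle=\langle a_x,Rb_y\rangle+\langle Ra_x,b_y\rangle,$$
this part contributes at most $4d_n^{-1/2}$, by (4.2).

*The part $H''$.* Let $a$ and $b$ be the restrictions of $|a_x|$ and $|b_y|$ to $V\setminus F$. Their entries are at most $1/n$. Distinct vertices have at most one common neighbour in $H''$. By Cauchy–Schwarz,
$$\langle a,H''b\rangle^2\le\sum_za(z)\,(H''b)(z)^2=\sum_{w,w'}b(w)b(w')\sum_{z\sim w,\ z\sim w'}a(z)\le\sum_wb(w)^2+\frac1n\le\frac2n.$$
By (4.1), this part contributes at most $2\sqrt{2/n}$.

Thus (S2) holds, and Lemmas 2.1 and 2.2 prove Theorem 1(c). ∎

## 5. Weakly compact operators on $L_1$

We use large sets of characters all of whose small subsets are independent. They play the role that restricted isometry matrices play in [FSZ].

Choose increasing integers $t_n$ and sets $\Gamma_n$ of $N_n=t_n^4$ non-trivial characters of $G_n=\{-1,1\}^{t_n}$ such that, for $n\ge2$:

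* $N_1+\dots+N_{n-1}\le\sqrt{N_n}$;
* every subset of $\Gamma_n$ of size at most $N_{n-1}^2$ is stochastically independent.

This is possible. For fixed $k$ and large $t$ we have $t^{4k}<2^t$. We can then successively choose $t^4$ vectors in $\mathbb F_2^t$, none of which is a sum of at most $k$ earlier ones. Any $k$ of them are linearly independent, so the corresponding characters are stochastically independent.

Let $G=\prod_nG_n$ with Haar measure $\lambda$. In this section and the next, $L_p=L_p(G)$. Put $\Gamma_M=\bigcup_{n\in M}\Gamma_n$ and $\Gamma=\Gamma_{\mathbb N}$. Define $T_M:\ell_1(\Gamma)\to L_1$ by $T_Me_\gamma=\gamma$ for $\gamma\in\Gamma_M$, and $T_Me_\gamma=0$ otherwise. Put
$$\Psi_n(S)=\frac1{N_n}\sum_{\gamma\in\Gamma_n}\langle Se_\gamma,\gamma\rangle.$$

**Proposition 5.1.** *This is a separating system, with $\|\Psi_n\|\le1$ and $\Psi_n(T_M)=1$ for $n\in M$. Moreover, $\Psi_n(S)\to0$ for every compact $S$.*

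*Proof.* The last assertion holds because the Riemann–Lebesgue lemma is uniform on compact subsets of $L_1$. Only (S2) needs further proof.

Let $A,B$ be contractions. Since $|T_Mx|\le\|x\|_1$ pointwise, we have $\|(A-A_L)T_MB\|\le\rho(A-A_L)$. By (2.1), we may therefore assume that $\|A\|_{2\to2}\le L<\infty$.

Let $n\notin M$ with $n\ge2$, and write $N=N_n$. For $\gamma\in\Gamma_n$ and $\eta\in\Gamma_M$, put $b_{\gamma\eta}=(Be_\gamma)(\eta)$ and $c_\eta=\sum_\gamma|b_{\gamma\eta}|$. Then
$$\Psi_n(AT_MB)=\frac1N\sum_{\gamma,\eta}b_{\gamma\eta}\langle A\eta,\gamma\rangle,\qquad\sum_\eta|b_{\gamma\eta}|\le1,\qquad\sum_\eta c_\eta\le N.$$
We divide the characters $\eta$ into three classes. In each estimate below, $\eta$ ranges over the class in question.

*Class 1: those in $\bigcup_{m<n}\Gamma_m$, and those with $c_\eta>\sqrt N$.* There are at most $2\sqrt N$ of them. By Bessel's inequality, their contribution is at most
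$$\frac1N\sum_\gamma\max_\eta|\langle A\eta,\gamma\rangle|\le\Big(\frac1N\sum_\eta\|A\eta\|_2^2\Big)^{1/2}\le\sqrt2\,LN^{-1/4}.$$

*Class 2: the remaining ones with $c_\eta\le1/N$.* For each $\gamma$ we have $\|\sum_\eta b_{\gamma\eta}\eta\|_1\le(\sum_\eta b_{\gamma\eta}^2)^{1/2}\le N^{-1/2}$. So their contribution is at most $N^{-1/2}$.

*Class 3: the rest.* There are at most $N^2$ of them, all in $\bigcup_{m>n}\Gamma_m$, so they are independent random signs. We argue as in [JPS, Lemma 2.1]. The functions $u_\eta=\sum_\gamma b_{\gamma\eta}\gamma$ depend only on $G_n$, and
$$\sum_\eta\|u_\eta\|_\infty^2\le\sum_\eta c_\eta^2\le N^{3/2}.$$
Partition $G$ according to the values $(\epsilon_\eta)$ of these signs. This gives
$$\Big|\int\sum_\eta\eta\,A^*u_\eta\Big|\le\mathbb E_\epsilon\Big\|A^*\sum_\eta\epsilon_\eta u_\eta\Big\|_\infty\le\mathbb E_\epsilon\max_{G_n}\Big|\sum_\eta\epsilon_\eta u_\eta\Big|\le N^{3/4}\sqrt{2\log(2|G_n|)}.$$
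The last step is the standard bound for a maximum of subgaussian variables. After division by $N=t_n^4$, the contribution is $O(t_n^{-1/2})$.

All three contributions tend to zero. ∎

Every $T_M$ factors through $L_2$, so it is weakly compact. Transfer the ideals of Lemma 2.2 to $\mathcal L(L_1)$ by Lemma 2.1, and intersect them with $\mathcal W$. The transferred operators $T_M$ still show that they are pairwise incomparable. They are non-zero, so they contain $\mathcal K$. This proves Theorem 2 for $[\mathcal K,\mathcal W]$.

## 6. The space $\ell_\infty$

We keep the notation of Section 5. There are only $\mathfrak c$ adjoint operators from $L_\infty$ to $\ell_\infty(\Gamma)$, so they cannot generate more than $2^{\mathfrak c}$ ideals. We will compose $T_{\mathbb N}^*$ with operators that are far from weak\* continuous. Within an almost disjoint family of sets $M$, such an operator will preserve any prescribed collection of the $T_M^*$ and destroy the others.

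### 6.1. Two lemmas on the measure algebra

Let $\Sigma$ be the measure algebra of $(G,\lambda)$. Sets and inequalities are understood modulo null sets. Subalgebras are only required to be closed under *finite* Boolean operations. A subset of $\Sigma$ is *dense* if every non-null set contains a non-null member of it.

Let $\kappa$ be the least cardinality of a dense subset of $\Sigma$. By [CKP], $\kappa$ is the least cardinality of a cofinal family of Lebesgue null sets. Since the null sets form a $\sigma$-ideal, $\kappa$ has uncountable cofinality.

The first lemma is known from [B] and [CKP]. We include the short proof.

**Lemma 6.1.** *Let $\phi:\mathbb N\to\mathbb N$. Let $\mathcal F$ be a family of fewer than $\kappa$ sequences $S=(S(k))_k$ of subsets of $\mathbb N$ with $|S(k)|\le\phi(k)$. Then there is a sequence $(j(k))_k$ such that, for each $S\in\mathcal F$, we have $j(k)\notin S(k)$ for infinitely many $k$.*

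*Proof.* Suppose not. Enumerate the clopen subsets of $G$ as $(C_j)$, and put
$$U_{S,l}=\bigcup\{C_j:\ k>l,\ j\in S(k),\ \lambda(C_j)\le2^{-k}/\phi(k)\}.$$
Then $\lambda(U_{S,l})\le2^{-l}$.

Let $F$ be a non-null closed set. Write $G\setminus F=\bigcup_{k\ge0}C_{j(k)}$ with $\lambda(C_{j(k)})\le2^{-k}/\phi(k)$ for $k\ge1$. By assumption, some $S\in\mathcal F$ has $j(k)\in S(k)$ for all large $k$. For large $l$, put $C=G\setminus\bigcup_{k\le l}C_{j(k)}$. Then $C\setminus U_{S,l}$ is contained in $F$ and has measure at least $\lambda(F)-2^{-l}>0$.

Thus the sets $C\setminus U_{S,l}$, with $C$ clopen, form a dense family of size less than $\kappa$. This is a contradiction. ∎

The second lemma is the main new tool.

**Lemma 6.2.** *Let $(\mathcal B_\xi)_{\xi<\kappa}$ be an increasing family of subalgebras of $\Sigma$ with dense union. There is a positive operator $P$ on $L_\infty$ that fixes $1_c$ for every $c\in\mathcal B_0$ and has the following property. For each countable $\mathcal D\subset L_\infty$, all sufficiently large $\xi<\kappa$ satisfy:*

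$(*)$ *If $g\in L_\infty$, $t\in\mathbb R$, $Z\in\mathcal B_\xi$, and $Z\cap\{Pg<t\}$ is non-null, then $Z$ contains a non-null $c\in\mathcal B_\xi$ such that $Pf<t$ on $c$ for every $f\in\mathcal D$ with $f\le g$.*

*Proof.* Let $\mathcal E_\xi$ be the set of positive operators on $L_\infty$ that fix $1_c$ for all $c\in\mathcal B_\xi$. These sets are semigroups of contractions containing the identity, and they decrease with $\xi$. They are compact for pointwise weak\* convergence. In this topology the map $Q\mapsto QR$ is continuous for each fixed $R$.

For $Q\in\mathcal E_\xi$ and $c\in\mathcal B_\xi$, we have
$$f\ge t\text{ on }c\quad\Longrightarrow\quad Qf\ge t\text{ on }c.\tag{6.1}$$
To see this, apply $Q$ to $f\ge t1_c-\|f\|_\infty1_{G\setminus c}$. The same holds for upper bounds.

*Step 1. There is $R_\xi\in\mathcal E_\xi$ such that, for all $Z\in\mathcal B_\xi$, $f\in L_\infty$ and $t\in\mathbb R$:*
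$$\text{if }Z\cap\{R_\xi f<t\}\text{ is non-null, it contains a non-null member of }\mathcal B_\xi.\tag{6.2}$$

Let $\widehat{\mathcal B}$ be the Boolean completion of $\mathcal B_\xi$. Sikorski's theorem [S] says that a homomorphism from a subalgebra into a complete Boolean algebra extends to the whole algebra. So there are homomorphisms $u:\Sigma\to\widehat{\mathcal B}$ and $v:\widehat{\mathcal B}\to\Sigma$, both equal to the identity on $\mathcal B_\xi$. The formula $R_\xi1_a=1_{vu(a)}$ defines an element of $\mathcal E_\xi$, by linearity and norm continuity.

Suppose $Z\cap\{R_\xi f<t\}$ is non-null. By uniform approximation, there is a simple $f'\ge f$ such that $Z\cap\{R_\xi f'<t\}$ is still non-null. This set equals $vu(a)$, where $a=Z\cap\{f'<t\}$. Hence $u(a)\ne0$. Since $\mathcal B_\xi$ is dense in its completion, there is a non-zero $c\in\mathcal B_\xi$ with $c\le u(a)$. Then
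$$c=v(c)\subset vu(a)\subset Z\cap\{R_\xi f<t\}.$$

*Step 2. Construction of $P$.* Recursively choose
$$P'_\xi\in\mathcal E_0\cap\bigcap_{\eta<\xi}\mathcal E_\eta P_\eta,\qquad P_\xi=R_\xi P'_\xi.$$
The semigroup property shows that the sets $\mathcal E_\xi P_\xi$ decrease and lie in $\mathcal E_0$. They are compact and non-empty, so the recursion continues at every stage. Finally, choose
$$P\in\bigcap_{\xi<\kappa}\mathcal E_\xi P_\xi.$$
Note that (6.2) also holds with $P_\xi$ in place of $R_\xi$.

*Step 3. For each $f\in L_\infty$, we have $P_\eta f=Pf$ for all sufficiently large $\eta$.*

Fix $\varepsilon>0$. Call a set $c$ *good at $\xi$* if $c\in\mathcal B_\xi$ and the values of $P_\xi f$ on $c$ lie in a closed interval of length $\varepsilon$. Every non-null $Z\in\mathcal B_\xi$ contains a non-null set that is good at $\xi$: apply (6.2) with $t=\operatorname{ess\,inf}_ZP_\xi f+\varepsilon$.

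So the good sets are dense, and countably many of them cover $G$. Call them $c_i$, with $c_i$ good at $\xi_i$. If $\eta\ge\sup_i\xi_i$, then $P_\eta$ and $P$ both belong to every $\mathcal E_{\xi_i}P_{\xi_i}$. By (6.1), $|P_\eta f-Pf|\le\varepsilon$ on every $c_i$, hence on $G$. Taking $\varepsilon=1,\frac12,\frac13,\dots$ proves the claim, because $\kappa$ has uncountable cofinality.

*Step 4. Verification of $(*)$.* For all large $\xi$, we have $P_\xi=P$ on $\mathcal D$. Let $g,t,Z$ be as in $(*)$. Since $P\in\mathcal E_\xi P_\xi$, (6.1) shows that $Z\cap\{P_\xi g<t\}$ is non-null. By (6.2), it contains a non-null $c\in\mathcal B_\xi$. If $f\in\mathcal D$ and $f\le g$, then $Pf=P_\xi f\le P_\xi g<t$ on $c$. ∎

### 6.2. Preserving some coordinates and destroying others

Let $\Pi$ denote the Yosida–Hewitt band projection [YH] of $L_\infty^*$ onto $L_1$, and also that of $\ell_\infty(\Gamma)^*$ onto $\ell_1(\Gamma)$. The latter is restriction to $c_0(\Gamma)$. Both $\Pi$ and $I-\Pi$ are positive contractions. If $0\le\sigma\in L_\infty^*$ and $\Pi\sigma=0$, then there are sets $E$ with $\sigma(1_E)=0$ and $\lambda(E)$ arbitrarily close to $1$.

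For $V,W\in\{\ell_1(\Gamma),L_1\}$ and $S\in\mathcal L(W^*,V^*)$, define
$$S^\flat=\Pi S^*|_V\in\mathcal L(V,W).$$
This operation is linear and contractive, and $(T^*)^\flat=T$. A similar passage to preduals is used in [JPS, §4].

For $M\subset\mathbb N$, let $\Sigma_M$ consist of the sets depending only on the factors $G_n$ with $n\in M$. Fix a family $\mathcal S$ of $\mathfrak c$ infinite subsets of $\mathbb N$ with pairwise finite intersections.

**Proposition 6.3.** *For every $\alpha\subset\mathcal S$ there is a contraction $P=P_\alpha$ on $L_\infty$ such that:*

(i) *if $M\in\alpha$, then $P$ is the identity on $L_\infty(\Sigma_M)$;*

(ii) *if $M\in\mathcal S\setminus\alpha$, then $(PB)^\flat T_M$ is compact for every $B\in\mathcal L(L_\infty)$.*

*Proof.* Let $\{a_\xi:\xi<\kappa\}$ be dense in $\Sigma$. Let $\mathcal Z_\xi$ be the algebra generated by the clopen sets and $\{a_\eta:\eta<\xi\}$. Then $|\mathcal Z_\xi|<\kappa$. Let $\mathcal B_\xi$ be the algebra generated by $\mathcal Z_\xi$ and all $\Sigma_{M'}$ with $M'\in\alpha$. Take $P$ from Lemma 6.2. Then (i) holds.

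Fix $M\in\mathcal S\setminus\alpha$. For $M'\in\alpha$, the set $M'\cap M$ is finite. Since the groups $G_n$ are finite, $\Sigma_{M'}$ lies in the algebra generated by the clopen sets and $\Sigma_{\mathbb N\setminus M}$. Consequently,
$$\text{each non-null }c\in\mathcal B_\xi\text{ contains a non-null }Z\cap b\text{ with }Z\in\mathcal Z_\xi,\ b\in\Sigma_{\mathbb N\setminus M}.\tag{6.3}$$

Every operator on $L_\infty$ is a difference of positive operators. So in (ii) we may assume that $B$ is a positive contraction. Put $A=(PB)^\flat\ge0$, and suppose that $AT_M$ is not compact.

Then there are $\delta>0$ and distinct characters $r_1,r_2,\ldots\in\Gamma_M$ with $\|Ar_i\|_1>5\delta$. We may take them from different sets $\Gamma_n$, so they are independent random signs.

*Step 1. Removing the singular part.* Let $\sigma=(I-\Pi)(PB)^*1$. Choose $E$ with $\sigma(1_E)=0$ and $\int_{G\setminus E}A1<\delta$. Define the positive contraction
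$$\Theta f=PB(1_Ef),\qquad f\in L_\infty.$$
If $|u|\le1$, then $|(I-\Pi)(PB)^*u|\le\sigma$. Therefore
$$\int u\,\Theta f=\int_Ef\,Au\qquad(|u|\le1,\ f\in L_\infty).\tag{6.4}$$

The functions $u_i=1_EAr_i$ are weakly null in $L_1$. Since $|Ar_i|\le A1$, they have norm greater than $4\delta$. Passing to a subsequence, we find orthogonal simple functions $g_i$ with
$$|g_i|\le1,\qquad\int u_ig_i\ge\delta.$$
Indeed, let $\mathbb E'$ be the conditional expectation onto the finite algebra generated by $g_1,\dots,g_{i-1}$. Choose the next $u_i$ with $\|\mathbb E'u_i\|_1<\delta$, and put $g_i=\frac12(I-\mathbb E')\operatorname{sgn}u_i$.

Let $v_i=r_i\Theta g_i$. Then $|v_i|\le1$, and $\int v_i\ge\delta$ by (6.4). Pass to a further subsequence such that $v_i\to v$ weakly in $L_2$ and $|\langle v_i-v,v_l-v\rangle|\le2^{-i-l}$ for $i\ne l$. For every set $I$ of $4^k$ indices, we then have
$$\Big\|4^{-k}\sum_{i\in I}v_i-v\Big\|_2\le3\cdot2^{-k}.\tag{6.5}$$
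Since $\int v\ge\delta$, there is a non-null $Z_0\in\bigcup_\xi\mathcal B_\xi$ on which $v\ge\delta$.

*Step 2. Small functions whose images are large somewhere.* For each $k$, partition $\mathbb N$ into sets $I_{k,j}$, $j\in\mathbb N$, of size $4^k$. By (6.5), we can choose signs $\epsilon_i$, depending on $k$ and $j$, such that the mean of $|4^{-k}\sum_{i\in I_{k,j}}v_i-v|$ over
$$O_{k,j}=\{r_i=\epsilon_i\text{ for all }i\in I_{k,j}\}$$
is at most $3\cdot2^{-k}$. Put
$$w_{k,j}=\Big|4^{-k}\sum_{i\in I_{k,j}}\epsilon_ig_i\Big|.$$
Then $0\le w_{k,j}\le1$, and orthogonality gives $\int w_{k,j}\le2^{-k}$.

On $O_{k,j}$, positivity gives $\Theta w_{k,j}\ge4^{-k}\sum_{i\in I_{k,j}}v_i$. Markov's inequality now bounds the conditional probability:
$$\lambda\big(Z_0\cap\{\Theta w_{k,j}<\delta/2\}\ \big|\ O_{k,j}\big)\le\frac{6\cdot2^{-k}}\delta.\tag{6.6}$$

Let $\mathcal D=\{B(1_Ew_{k,j}):k,j\in\mathbb N\}$. Fix $\xi$ so large that $(*)$ holds for $\mathcal D$ and $Z_0\in\mathcal B_\xi$.

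*Step 3. Choosing one $j$ for each $k$.* For fixed $k$, the functions
$$e_{k,j}=\frac{1_{O_{k,j}}}{\lambda(O_{k,j})}-1,\qquad j\in\mathbb N,$$
are orthogonal and $\Sigma_M$-measurable, with $\|e_{k,j}\|_2^2\le2^{4^k}$. Let $Z\in\mathcal Z_\xi$. Apply Bessel's inequality with the coordinates outside $M$ held fixed, and then integrate. This gives
$$\sum_j\big\|\mathbb E(1_Ze_{k,j}\mid\Sigma_{\mathbb N\setminus M})\big\|_2^2\le2^{4^k}.$$
Let $S_Z(k)$ be the set of $j$ for which the norm in this sum exceeds $1/k$. Then $|S_Z(k)|\le k^22^{4^k}$. For $j\notin S_Z(k)$ and *every* $b\in\Sigma_{\mathbb N\setminus M}$,
$$\lambda(Z\cap b\mid O_{k,j})=\lambda(Z\cap b)+\int_b1_Ze_{k,j}\ge\lambda(Z\cap b)-\frac1k.$$
Apply Lemma 6.1 to $\{S_Z:Z\in\mathcal Z_\xi\}$. By (6.3), the resulting sequence $(j(k))$ satisfies
$$\limsup_{k\to\infty}\lambda(c\mid O_{k,j(k)})>0\qquad\text{for every non-null }c\in\mathcal B_\xi.\tag{6.7}$$

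*Step 4. The contradiction.* Let $w=\sup_{k\ge k_0}w_{k,j(k)}$. Then $0\le w\le1$ and $\int w\le2^{1-k_0}$. By (6.4), for large $k_0$,
$$\int\Theta w\le\int w\,A1<\frac\delta2\lambda(Z_0).$$
Hence $\Theta w<\delta/2$ on a non-null subset of $Z_0$.

Apply $(*)$ with $g=B(1_Ew)$ and $t=\delta/2$. We obtain a non-null $c\in\mathcal B_\xi$ with $c\subset Z_0$, on which $\Theta w_{k,j(k)}<\delta/2$ for all $k\ge k_0$. By (6.6), $\lambda(c\mid O_{k,j(k)})\to0$. This contradicts (6.7). ∎

### 6.3. Proof of Theorem 1(a)

By Pełczyński's theorem, $L_\infty\cong\ell_\infty$. By Lemma 2.1, we may therefore work in $\mathcal L(L_\infty,\ell_\infty(\Gamma))$. For $M\in\mathcal S$, define
$$p_M(S)=\sup_{A,B}\ \limsup_{n\in M,\ n\to\infty}\big|\Psi_n\big((ASB)^\flat\big)\big|,$$
where $A$ and $B$ range over the contractions on $\ell_\infty(\Gamma)$ and $L_\infty$ respectively. This is a seminorm, and
$$p_M(S)\le\|S\|,\qquad p_M(ASB)\le\|A\|\,p_M(S)\,\|B\|.$$

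For $\alpha\subset\mathcal S$, put $S_\alpha=T_{\mathbb N}^*P_\alpha$. We claim that
$$p_M(S_\alpha)=\begin{cases}1,&M\in\alpha,\\0,&M\notin\alpha.\end{cases}\tag{6.8}$$

If $M\in\alpha$, let $B$ be the conditional expectation onto $\Sigma_M$. By Proposition 6.3(i), $S_\alpha B=T_{\mathbb N}^*B=T_M^*$. Hence $(S_\alpha B)^\flat=T_M$, and $p_M(S_\alpha)=1$.

Now let $M\notin\alpha$. The operator $T_{\mathbb N}^*$ takes values in $c_0(\Gamma)$, so $T_{\mathbb N}^{**}=T_{\mathbb N}\Pi$. Thus, for all $A$ and $B$,
$$(AS_\alpha B)^\flat=(P_\alpha B)^\flat T_MA^\flat+(P_\alpha B)^\flat T_{\mathbb N\setminus M}A^\flat.$$
The first summand is compact by Proposition 6.3(ii), so $\Psi_n$ tends to zero on it. On the second summand, $\Psi_n$ tends to zero along $M$, by (S2). This proves (6.8).

For each ultrafilter $\mathcal U$ on $\mathcal S$, the set
$$\{S:\lim_{M\to\mathcal U}p_M(S)=0\}$$
is a closed ideal. By (6.8), it contains $S_\alpha$ if and only if $\alpha\notin\mathcal U$. These $2^{2^{\mathfrak c}}$ ideals are therefore pairwise incomparable. ∎

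Every copy of $\ell_\infty$ in a Banach space is complemented. So Lemma 2.1 also gives the extension stated after Theorem 1.

## 7. Large ideals on $L_1$

We now finish the proof of Theorem 2. On a product of finite probability spaces, write $f=\sum_If_I$ for the orthogonal Hoeffding decomposition. Here $I$ runs over the finite sets of coordinates. The function $f_I$ depends only on the coordinates in $I$ and has mean zero in each of them.

We use the following case of the general hypercontractivity theorem [O, Chapter 10]. For each $v$ there is $p(v)\in(1,2)$ such that, on every product of uniform probability spaces with at most $v$ points each,
$$\sum_I4^{-|I|}\|f_I\|_2^2\le\|f\|_{p(v)}^2.\tag{7.1}$$

Choose a new sequence of graphs $H_n$ from [LPS], with vertex sets $V_n$, increasing sizes $v_n$ and degrees $d_n\ge16$. Writing $p_n=p(v_{n-1})$, we require, for $n\ge2$,
$$d_n\ge n^2d_{n-1}^2,\qquad d_nv_n^{1/2-1/p_n}\le\frac1n.$$
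This is possible by choosing first $d_n$ and then $v_n$. In particular, $d_n/v_n\to0$.

Let $\Omega=\prod_{(n,k)\in\mathbb N^2}V_n$, with the product of the uniform measures, and identify $L_1$ with $L_1(\Omega)$. For $D\subset\mathbb N^2$, let $U_D$ be the product Markov operator that acts by $H_n/d_n$ in each coordinate $(n,k)\in D$ and by averaging in every other coordinate. It is a positive contraction on every $L_p$, and $U_D1=1$.

Let $\chi_x^{n,k}$ be the indicator of $\{\omega:\omega_{n,k}=x\}$. Define
$$\psi_{n,k}(S)=\sum_{x,y\in V_n}H_n(x,y)\,\langle S\chi^{n,k}_y,\chi^{n,k}_x\rangle.$$
Then $\psi_{n,k}(U_D)=1$ for $(n,k)\in D$. We also have
$$|\psi_{n,k}(S)|\le\rho(S),\qquad|\psi_{n,k}(S)|\le d_nv_n^{1/2-1/p}\|S\|_{p\to2}\quad(1\le p\le2).\tag{7.2}$$
The first bound follows from $\sum_y\|S\chi_y^{n,k}\|_1\le\rho(S)$. The second follows by applying Cauchy–Schwarz to each of the $d_nv_n$ non-zero terms.

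**Lemma 7.1.** *If $D\subset M\times\mathbb N$ and $A,B$ are contractions on $L_1$, then $\sup_k|\psi_{n,k}(AU_DB)|\to0$ as $n\to\infty$ with $n\notin M$.*

*Proof.* Since $|B_L|1\le L$ and $U_D1=1$,
$$\rho(AU_DB-A_{L'}U_DB_L)\le\rho(B-B_L)+L\,\rho(A-A_{L'}).$$
The right side can be made arbitrarily small by choosing first $L$ and then $L'$. By (2.1) and (7.2), we may therefore assume that $A$ and $B$ have norm at most some constant $C$ on every $L_p$.

Let $n\notin M$ with $n\ge2$, and put $D'=\{(m,k)\in D:m<n\}$. The operator $U_D$ preserves each Hoeffding component. It vanishes on the component indexed by $I$ unless $I\subset D$, and then its norm there is at most $\prod_{(m,k)\in I}2d_m^{-1/2}$. Each factor is at most $1/2$. Hence
$$\|U_D-U_{D'}\|_{2\to2}\le2d_{n+1}^{-1/2},\qquad\|U_{D'}\|_{p_n\to2}\le1.$$
For the second estimate, apply (7.1) to the conditional expectation of $f$ onto the coordinates in $D'$. Now (7.2) gives
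$$|\psi_{n,k}(AU_DB)|\le C^2\big(2d_nd_{n+1}^{-1/2}+d_nv_n^{1/2-1/p_n}\big)\le\frac{3C^2}n.\qquad∎$$

**The interval $[\mathcal R,\mathcal{DP}]$.** By Lemma 7.1, $T_M=U_{M\times\{1\}}$ and $\Psi_n=\psi_{n,1}$ form a separating system.

The bound on the Hoeffding components shows that $T_M$ is a norm limit of finite-rank operators on $L_2$. A weakly compact subset of $L_1$ is uniformly integrable, so it is uniformly approximable in $L_1$ by bounded subsets of $L_2$. Its image under $T_M$ is therefore relatively compact. Thus $T_M\in\mathcal{DP}$.

A representable operator $S$ has an integrable kernel on $\Omega\times\Omega$. The number $\Psi_n(S)$ is the integral of this kernel over a set of measure $d_n/v_n$, so it tends to zero. Lemma 2.2 applies with $\mathcal I_0=\mathcal R$ and $\mathcal I_1=\mathcal{DP}$.

**The interval $[\mathcal{DP},\mathcal M]$.** Take $T_M=U_{M\times\mathbb N}$ and $\Psi_n=\lim_{k\to\mathcal V}\psi_{n,k}$, the pointwise limit along a free ultrafilter $\mathcal V$. By Lemma 7.1, this is again a separating system.

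As $k\to\infty$, the functions $\chi_x^{n,k}$ tend to the constant $1/v_n$, weak\* in $L_\infty$ and weakly in $L_1$. If $S\in\mathcal{DP}$, then $S\chi_y^{n,k}\to S1/v_n$ in norm. Hence
$$\Psi_n(S)=\frac{d_n}{v_n}\int S1\longrightarrow0.$$
Lemma 2.2 gives $2^{\mathfrak c}$ pairwise incomparable closed ideals containing $\mathcal{DP}$. They are proper, so they lie in $\mathcal M$. This completes the proof of Theorem 2. ∎

## 8. Proof of Theorem 3

The upper bounds were noted in Section 2. By Lemma 2.1, lower bounds pass from a complemented subspace to the whole space.

If $X$ is non-separable, it has a summand isomorphic to $\ell_\infty$, and Theorem 1(a) applies.

Now let $X$ be separable. We obtain $2^{\mathfrak c}$ closed ideals if one of its summands is:

* $L_p$ with $1<p\ne2<\infty$, by [JS];
* $L_1$, by Theorem 2;
* a space $C(K)$ not isomorphic to $c_0$, by Theorem 1(b).

Otherwise, every summand is isomorphic to $c_0$ or to some $\ell_p$ with $p<\infty$. If two different such spaces occur, we obtain $2^{\mathfrak c}$ closed ideals from Theorem 1(c) for the pair $\{\ell_1,c_0\}$, and from [FSZ] for every other pair. If only one occurs, then $X$ is isomorphic to it, and [GMF] applies. ∎
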